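# Christoffel functions without the Szegő condition, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bergman measures of a Bernstein–Markov measure $\mu$ converge weakly to the equilibrium measure $\mu_{\rm eq}$. We prove the pointwise theorem on generic real submanifolds of any codimension, for any big line bundle on a projective manifold. The normalized Christoffel function converges $\mu_{\rm eq}$-almost everywhere to $d\mu/d\mu_{\rm eq}$, and the rescaled Bergman kernel has an explicit universal limit. No condition is placed on the density or on the singular part of $\mu$. In one variable this removes the Szegő condition from the theorems of Máté–Nevai–Totik and Totik. In several variables it proves a conjecture of Berman and Ortega-Cerdà and solves their bulk universality problem.

## 1. Introduction

### 1.1 The problem

Let $X$ be a connected projective manifold of dimension $n$, and let $L$ be a big line bundle with a continuous metric. In a local frame, write the length of $s\in H^0(X,L^k)$ as $|s|_{k\phi}=|s|e^{-k\phi}$. For a finite positive Borel measure $\mu$ put
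$$\|s\|^2=\int|s|_{k\phi}^2\,d\mu,\qquad B_k(x)=\sup_{\|s\|\le1}|s(x)|^2_{k\phi},\qquad N_k=\dim H^0(X,L^k).$$
The *Christoffel function* is $1/B_k$. The *Bergman kernel* in a frame is $K_k(\zeta,\zeta')=\sum s_i(\zeta)\overline{s_i(\zeta')}$, where $(s_i)$ is an orthonormal basis. The *unweighted polynomial case* is $X=\mathbb P^n$, $L=\mathcal O(1)$, with $\phi=0$ on a large ball of $\mathbb C^n$.

Let $E\supset\operatorname{supp}\mu$ be compact and non-pluripolar. Let $V$ be the upper semicontinuous regularization of the supremum of all plurisubharmonic (psh) weights on $L$ that are $\le\phi$ on $E$. The equilibrium measure is $\mu_{\rm eq}=(dd^cV)^n/\operatorname{vol}(L)$. The pair $(E,\phi)$ is *regular* if $V\le\phi$ on $E$. The measure $\mu$ is *Bernstein–Markov* if $\sup_EB_k\le e^{o(k)}$.

For such $\mu$, Berman, Boucksom and Witt Nyström [BBW, Theorem B] proved that
$$N_k^{-1}B_k\,\mu\to\mu_{\rm eq}\quad\text{weakly}.\tag{1.1}$$
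Finski [F1, F2] proved that $|K_k|^2$ concentrates weakly on the diagonal, and deduced a Toeplitz calculus for continuous symbols. We ask whether (1.1) holds pointwise, and what the kernel looks like at the scale on which it concentrates.

### 1.2 The best previous results

**One variable.** Máté, Nevai and Totik [MNT] proved almost everywhere convergence on the circle under Szegő's condition $\log\mu'\in L^1$. Totik [T1] treated regular measures on the line, on intervals where that condition holds. Sine kernel universality is due to Lubinsky [Lu] for continuous positive densities and to Totik [T2] under the local Szegő condition.

Without Szegő's condition, convergence was known in $L^1$ on intervals where $\mu'>0$ a.e. [Si], and almost everywhere for ergodic Jacobi matrices [ALS]. Eichinger, Lukić and Simanek [ELS] obtained the sine kernel a.e. on $\{\mu'>0\}$ for arbitrary measures. Their scale is $1/K_k(x,x)$, whose size they do not determine.

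**Several variables.** For volume forms on $X$, pointwise asymptotics are due to Tian and Bouche for positive metrics and to Berman [Be] for big line bundles. For real sets, Xu and Kroó–Lubinsky treated model domains such as the ball and simplex; see [KL]. The strongest result I know is Huang's [H], for centrally symmetric convex bodies and positive continuous densities.

Berman and Ortega-Cerdà [BO] proved $B_k\asymp k^n$ on compact real algebraic manifolds. They conjectured a.e. convergence there and on convex domains, and posed the universality problem [BO, §1.7]. Marinescu and Vu [MV] proved $B_k=O(k^n)$ for smooth measures on totally real manifolds, and larger polynomial bounds on generic ones.

### 1.3 Results

Let $M\subset X$ be a locally closed *generic* $C^2$ submanifold of real codimension $d$, where $0\le d\le n$. This means that locally $M=\{\rho=0\}$, with $\rho$ valued in $\mathbb R^d$ and $\partial\rho_1\wedge\dots\wedge\partial\rho_d\ne0$. Examples are open sets, real hypersurfaces, and $\mathbb R^n\subset\mathbb C^n$. Assume that $\phi$ is $C^2$ near $M$, and put $m=n-d$.

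For $\zeta=(z,w)\in\mathbb C^m\times\mathbb C^d$ let
$$\|\zeta\|=\max(|z|^2,|w|),\qquad D_r\zeta=(\sqrt r\,z,rw).$$
At each $x\in M$ there are *normal coordinates* and a frame, constructed in §2, in which
$$\rho=\operatorname{Im}w+H(z)+o(\|\zeta\|),\qquad \phi=Q(z)+o(\|\zeta\|).$$
Here $Q$ is a Hermitian form and $H$ is the $\mathbb R^d$-valued Levi form. Put $Q_\xi=Q+\xi\cdot H$ for $\xi\in\mathbb R^d$.

Let $\sigma$ be the volume measure on $M$ that equals $dz\,d\operatorname{Re}w$ at each $x$ in these coordinates. Let $\mu'$ be the density of the absolutely continuous part of $\mu$ with respect to $\sigma$. "Almost every" refers to $\sigma$, whose null sets do not depend on the local choices.

**Theorem A.** *For every finite measure $\mu$ and almost every $x\in M$ with $\mu'(x)>0$,*
$$\limsup_{k\to\infty}k^{-n}B_k(x)<\infty.$$

**Theorem B.** *Let $(E,\phi)$ be regular, let $M$ be relatively open in $E$, and let $\mu$ be Bernstein–Markov. There is an open set $\mathcal B\subset M$, the bulk, independent of $\mu$, such that $\mu_{\rm eq}(M\setminus\mathcal B)=0$ and the following hold.*

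1. *For $x\in\mathcal B$ there is a convex body $\Delta_x\subset\mathbb R^d$, continuous in $x$, whose support function $h_x$ satisfies*
$$V-\phi=h_x(\rho)+o(|\rho|)\quad\text{as }\zeta\to x.\tag{1.2}$$
*The form $Q_\xi$ is positive definite for $\xi\in\operatorname{int}\Delta_x$. Define*
$$\mathcal K_x(\zeta,\zeta')=\frac{(2/\pi)^m}{(2\pi)^d}\int_{\Delta_x}\det Q_\xi\;e^{2Q_\xi(z,z')-i\xi\cdot(w-\bar w')}\,d\xi.\tag{1.3}$$
*On $\mathcal B$, the measure $\mu_{\rm eq}$ is absolutely continuous, with positive continuous density $n!\,\mathcal K_x(0,0)/\operatorname{vol}(L)$.*

2. *For almost every $x\in\mathcal B$,*
$$\lim_{k\to\infty}\frac{N_k}{B_k(x)}=\frac{d\mu}{d\mu_{\rm eq}}(x).$$

3. *For almost every $x\in\mathcal B$ with $\mu'(x)>0$, locally uniformly on $\mathbb C^n\times\mathbb C^n$,*
$$k^{-n}K_k(D_{1/k}\zeta,D_{1/k}\zeta')\to\mathcal K_x(\zeta,\zeta')/\mu'(x).$$

4. *On an open subset of $\mathcal B$ where $\mu=\mu'\sigma$ with $\mu'$ positive and continuous, parts 2 and 3 hold at every point, locally uniformly in $x$.*

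When $d=0$, the integral in (1.3) is evaluation at a point and $\mathcal K_x$ is the Bargmann–Fock kernel. When $d=n$, it is a Paley–Wiener kernel.

On the line no assumption on the support is needed. It may, for example, be a Cantor set.

**Theorem C.** *Let $\mu$ be a compactly supported measure on $\mathbb R$, regular in the sense of Stahl–Totik, with support $E$. Let $\mu'$ and $\mu_{\rm eq}'$ denote Lebesgue densities. For Lebesgue-a.e. $x\in E$,*
$$k/K_k(x,x)\to\mu'(x)/\mu'_{\rm eq}(x).$$
*For a.e. $x$ with $\mu'(x)>0$, locally uniformly in $a,b\in\mathbb C$,*
$$\frac1kK_k\Big(x+\frac ak,x+\frac bk\Big)\to\frac{\sin\big(\pi\mu'_{\rm eq}(x)(a-\bar b)\big)}{\pi\mu'(x)(a-\bar b)}.$$

On the unit circle, $\mu'>0$ a.e. implies the Bernstein–Markov property [ST, Chapters 3–4]. So Theorem B gives the conclusion of [MNT] under that hypothesis alone. Further consequences are in §9. We do not treat edge points or rates of convergence.

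### 1.4 Method

There are two main new steps. In §3, a Marcinkiewicz integral replaces the Szegő integral in a self-improving growth estimate. In §5, we prove (1.2) by comparing $V$ with approximate translates of itself. For convex bodies in $\mathbb R^n$, the directional derivatives of $V$ and the density of $\mu_{\rm eq}$ were found in [BT, BLMR] from explicit descriptions of $V$.

Identifying a limit kernel by compactness and peak functions is an established scheme; compare [Be, H]. The Gaussian factor in §6 is borrowed from [BO].

## 2. Local geometry

Work in a small coordinate ball $W$ centred on $M$, with coordinates $(z,w)$ such that $d\rho=\operatorname{Im}dw$ at the centre. Then $M$ is a graph over $(z,\operatorname{Re}w)$. For $a\in W$ put $\ell_a=2i\,\partial\rho(a):\mathbb C^n\to\mathbb C^d$, so that $d\rho_a=\operatorname{Im}\ell_a$. Define affine charts and boxes by
$$\kappa_a(\zeta)=\big(z(\zeta)-z(a),\ \ell_a(\zeta-a)\big),\qquad \mathsf d(a,\zeta)=\|\kappa_a\zeta\|,\qquad P(a,r)=\{\mathsf d(a,\cdot)<r\}.$$
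We have
$$\mathsf d(a,\zeta)\asymp|\zeta-a|^2+|\ell_a(\zeta-a)|\le C|\zeta-a|,\qquad |\ell_a-\ell_b|\le C|a-b|.$$
Hence $\mathsf d$ is symmetric and satisfies the triangle inequality, both up to constant factors. Also $\sigma(P(a,r))\asymp r^n$ for $a\in M$.

Lebesgue's differentiation theorem therefore holds for these boxes. In particular, almost every $x\in M$ satisfies
$$|\mu-\mu'(x)\sigma|\,(P(x,r))=o(r^n).\tag{2.1}$$

In the chart $\kappa_x$, the quadratic Taylor part of $\rho(z,0)$ is $\operatorname{Im}q(z)+H(z)$, with $q$ holomorphic. *Normal coordinates* are obtained by replacing $w$ with $w+q(z)$. This change fixes the points $(0,w)$, commutes with translations in $w$, and alters $\|\zeta\|$ by a bounded factor. Choose the frame that removes the pluriharmonic terms of degree $\le2$ from $\phi$.

Put $\rho_0=\operatorname{Im}w+H(z)$. For every $\varepsilon>0$, on some ball around $0$,
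$$|\rho-\rho_0|+|\phi-Q|\le\varepsilon|z|^2+C_\varepsilon|w|^2.\tag{2.2}$$
Let $M_0=\{\rho_0=0\}$, with measure $\sigma_0=dz\,d\operatorname{Re}w$. If (2.1) holds, the measures $\mu_k=k^n(D_k)_*(\mu|_W)$ satisfy
$$\mu_k\to\mu'(x)\sigma_0\ \text{ vaguely},\qquad \mu_k\{\|\zeta\|<R\}\le CR^n\ \text{ for all }R>0.\tag{2.3}$$

**Lemma 2.1.** *Let $a$ lie in a fixed compact subset of $M\cap W$, let $r$ be small, and let $\psi\le0$ be psh on $P(a,4r)$. Then*
$$\int_{P(a,r)}|\psi|\,d\sigma\le Cr^n\,\Big|\sup_{P(a,r)}\psi\Big|.$$

*Proof.* Pull back by $\kappa_a^{-1}D_r$, and write $P_t=\{\|\zeta\|<t\}$. The function $\tilde\rho=r^{-1}\rho\circ\kappa_a^{-1}D_r$ is uniformly bounded in $C^2(P_4)$, and $2i\,\partial\tilde\rho/\partial w=I+O(\sqrt r)$.

For a large fixed $C$, the function
$$\chi_\varepsilon=(|\tilde\rho|^2+\varepsilon^2)^{1/2}+C|\zeta|^2$$
has Levi form at least $|\nu|^2$ on each vector $\nu$. Where $|\tilde\rho|\le\varepsilon$, the Levi form is at least $|\nu|^2+|\partial\tilde\rho(\nu)|^2/(3\varepsilon)$, so its determinant is at least $c\varepsilon^{-d}$. Letting $\varepsilon\to0$, we see that $(dd^c\chi_0)^n$ dominates $cr^{-n}$ times the pullback of $\sigma$.

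The Chern–Levine–Nirenberg inequality [D1, III.3] and compactness of negative psh functions now give
$$\int_{P_1}|\psi|\,(dd^c\chi_0)^n\le C\|\chi_0\|_\infty^n\|\psi\|_{L^1(P_2)}\le C'\,\Big|\sup_{P_1}\psi\Big|.\qquad\square$$

## 3. The growth estimate

In this section $\mu$ is arbitrary. Let $Y=\{\mu'\ge1/j\}$ for an integer $j$. Let $G\subset M\cap W$ be a compact set such that, for some $c_0>0$ and some small $r_0>0$,
$$\sigma(Y\cap P(a,r))\ge c_0r^n\qquad(a\in G,\ 0<r\le r_0).\tag{3.1}$$
By the density theorem, countably many such sets $G$, with $j$ varying, cover almost all of $\{\mu'>0\}\cap W$.

Throughout the section, $k$ is large, $s\in H^0(X,L^k)$ satisfies $\|s\|^2\le k^{-n}$, and
$$u=\log^+|s|_{k\phi},\qquad S_a(r)=\sup_{P(a,r)}u.$$
Constants do not depend on $k$ or $s$. There is $C_1$ such that $\log|s|_{k\phi}+C_1k|\zeta-a|^2$ and $u+C_1k|\zeta-a|^2$ are psh on $W$ for every $a$.

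**Lemma 3.1.** *We have $u\le Ck$ on $X$. Moreover, there is $\alpha\in(0,1)$ such that*
$$S_a(t)\le C(t/r)^\alpha\big(S_a(r)+kr\big)\qquad(a\in G,\ 1/k\le t\le r\le r_0).$$
*In particular, $u\le Ck^{1-\alpha}$ on $G$.*

*Proof.* Chebyshev's inequality gives $\sigma(Y\cap\{u>0\})\le jk^{-n}$. Define $R_0$ by $c_0R_0^n=2j$. For $R_0/k\le r\le r_0/4$, the function $u$ then vanishes on a subset of $M\cap P(a,r)$ of measure at least $c_0r^n/2$.

Choose $C_2$ so that $C_1|\zeta-a|^2\le C_2r$ on $P(a,4r)$, and apply Lemma 2.1 to
$$\psi=u+C_1k|\zeta-a|^2-S_a(4r)-C_2kr.$$
We have $\psi\le-S_a(4r)$ where $u=0$, and $\sup_{P(a,r)}\psi\ge S_a(r)-S_a(4r)-C_2kr$. Thus, for a fixed $\theta\in(0,\frac12]$,
$$S_a(r)\le(1-\theta)S_a(4r)+C_2kr.\tag{3.2}$$
Iteration gives the decay estimate with $4^{-\alpha}=1-\theta$. The range $1/k\le t\le R_0/k$ only changes the constant.

Suppose $S=\sup_Xu>0$. The functions $k^{-1}(\log|s|_{k\phi}-S)$ have supremum zero and become psh on adding $\phi$, so they are bounded in $L^1(X)$. Hence $S_a(r_0/4)\ge S-Ck$ for a fixed $a\in G$. Now (3.2) gives $\theta S\le Ck$. $\square$

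### Good points

Put $\delta(\zeta)=\min_{a\in G}\mathsf d(a,\zeta)$. Fix $x\in G$ and use the chart $\kappa_x$. Every $\zeta$ near $0$ can be written
$$\zeta=p+(0,iy),\qquad p\in M,\quad |y|\asymp|\rho(\zeta)|,\quad \|p\|+|y|\le C\|\zeta\|.\tag{3.3}$$
We claim that almost every $x\in G$ satisfies
$$\delta(\zeta)\le C|\rho(\zeta)|+o(\|\zeta\|),\tag{3.4}$$
and, if $d\ge1$,
$$\int_{y\in\mathbb R^d,\ |y|<r_0}\frac{\delta(0,y)^\alpha}{|y|^{d+\alpha}}\,dy<\infty.\tag{3.5}$$

At a density point of $G$ we have $\delta(p)=o(\|p\|)$ for $p\in M$. Together with (3.3), this gives (3.4).

For (3.5), recall Marcinkiewicz's theorem: if $G'\subset\mathbb R^d$ is compact, then
$$\int_{|t'-t|<1}\frac{\operatorname{dist}(t',G')^\alpha}{|t'-t|^{d+\alpha}}\,dt'<\infty\quad\text{for a.e. }t\in G'.$$
Indeed, for each fixed $t'$, the integral of the integrand over $t\in G'$ is bounded by a constant.

Apply this to the slices $G\cap\{z=\text{const}\}$, parametrized by $\operatorname{Re}w$ in the original coordinates. The points $\kappa_x^{-1}(0,y)$, $y\in\mathbb R^d$, form the tangent plane at $x$ to the slice of $M$, and lie within $O(|y|^2)$ of that slice. Since $\mathsf d$ is bounded by a multiple of the Euclidean distance, Fubini's theorem gives (3.5).

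Call $x$ *good* if $\mu'(x)>0$, (2.1) holds, and (3.4) and (3.5) hold for some such $G\ni x$. Almost every point of $\{\mu'>0\}$ is good. For a unit vector $e\in\mathbb R^d$ and small $b>0$ put
$$I(e,b)=\int_{-b}^b\frac{(\delta(0,\tau e)+\tau^2)^\alpha}{|\tau|^{1+\alpha}}\,d\tau.$$
By (3.5), $I(e,b)\to0$ as $b\to0$, both for a.e. $e$ and in $L^1(S^{d-1})$.

**Proposition 3.2.** *Let $x$ be good.*

(a) *Near $x$ we have $\log|s|_{k\phi}\le C(1+k\|\zeta\|)$.*

(b) *If $d\ge1$, then for each $\varepsilon>0$ there are $R_\varepsilon,r_\varepsilon>0$ with the following property. Let $R_\varepsilon/k\le r\le\min(r_\varepsilon,b/2)$, and let $p\in M$ with $\|p\|\le r$. Suppose that $\beta\in\mathbb R$, $\gamma\ge0$ and*
$$k^{-1}\log|s|_{k\phi}(p+(0,\tau e))\le\beta\operatorname{Im}\tau+\gamma b\qquad(|\tau|=b,\ \operatorname{Im}\tau\ge0).\tag{3.6}$$
*Then*
$$\log|s|_{k\phi}(p+(0,ire))\le kr\big(\beta+2\gamma+C(b+\varepsilon+I(e,b))\big).$$

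Part (a) at $\zeta=0$ is **Theorem A**.

*Proof.* Write $S(r)=S_x(r)$ for $r\le r_0$, and $S(r)=\sup_Xu$ for $r>r_0$. For a parameter $R\ge1$, to be fixed later, put
$$A=k+\sup_{r\ge R/k}S(r)/r<\infty.$$
We will show that $A\le Ck+A/2$. Until $R$ is fixed, constants do not depend on it.

*Step 1: $u$ is small near $G$.* For small $r\ge R/k$ and $\|\zeta\|\le r$,
$$u(\zeta)\le CA\,r^{1-\alpha}\big(\delta(\zeta)+1/k\big)^\alpha.\tag{3.7}$$
To see this, choose $a\in G$ with $\mathsf d(a,\zeta)=\delta(\zeta)$. Then $t=\delta(\zeta)+1/k\le C'r$, and $P(a,C'r)\subset P(x,C''r)$. Apply Lemma 3.1 with the radii $t$ and $C'r$.

*Step 2: a Poisson integral.* Assume $d\ge1$. For each $\varepsilon>0$ there are $R_\varepsilon,r_\varepsilon$ such that
$$\frac1\pi\int_{-b}^b\frac{\eta\;u(p+(0,\tau e))}{\tau^2+\eta^2}\,d\tau\le Ar\big(\varepsilon+CI(e,b)\big)\tag{3.8}$$
whenever $\max(R,R_\varepsilon)/k\le r\le r_\varepsilon$, $0<\eta\le r$, $p\in M$ and $\|p\|\le r$.

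Split the integral at $|\tau|=\Lambda r$, where $\Lambda\ge1$. For $|\tau|\ge\Lambda r$ we have $\|p+(0,\tau e)\|\le2|\tau|$ and
$$\mathsf d\big((0,\tau e),\,p+(0,\tau e)\big)\le C(r+|\tau|\sqrt r)\le C'(r+\tau^2).$$
So (3.7) gives
$$u(p+(0,\tau e))\le CA|\tau|^{1-\alpha}\big(r^\alpha+(\delta(0,\tau e)+\tau^2)^\alpha\big).$$
The Poisson kernel is at most $r/\tau^2$, so this range contributes at most $CAr(\Lambda^{-\alpha}+I(e,b))$.

For $|\tau|\le\Lambda r$ we have $\rho(p+(0,\tau e))=O(|\tau|(|p|+|\tau|))$. This is $o(r)$ as $r\to0$ with $\Lambda$ fixed. By (3.4) and (3.7), this range contributes at most
$$CAr\,\Lambda^{1-\alpha}\big(o(1)+1/R_\varepsilon\big)^\alpha.$$
Choosing first $\Lambda$, and then $R_\varepsilon$ and $r_\varepsilon$, proves (3.8).

*Step 3: a half-disc.* Assume also (3.6) and $r\le b/2$. The function
$$g(\tau)=\log|s|_{k\phi}(p+(0,\tau e))+Ck|\tau|^2-k\beta\operatorname{Im}\tau$$
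is subharmonic. On $[-b,b]$ it is at most $u+Ck\tau^2$. On the upper semicircle it is at most $k\gamma b+Ckb^2$.

In the half-disc, the harmonic measure of the semicircle at $i\eta$ is at most $2\eta/b$. On the diameter, harmonic measure is dominated by the Poisson kernel of the half-plane. Hence (3.8) gives
$$\log|s|_{k\phi}(p+(0,i\eta e))\le k\eta(\beta+2\gamma+Cb)+Ar\big(\varepsilon+CI(e,b)\big).\tag{3.9}$$

*Step 4: absorption.* By Lemma 3.1, (3.6) always holds with $\beta=0$ and $\gamma=C/b$. Write $\zeta\in P(x,4r)\setminus M$ as in (3.3), and apply (3.9) with $r$ replaced by $Cr$. This gives
$$u(\zeta)\le C_bkr+CAr\big(\varepsilon+I(y/|y|,b)\big).$$
By the sub-mean inequality, $S(r)$ is at most $Ckr$ plus a constant times the mean of $u$ over $P(x,4r)$. The map $\zeta\mapsto(z,\operatorname{Re}w,y)$ preserves Lebesgue measure. Therefore
$$S(r)\le C_b'kr+CAr\Big(\varepsilon+\int_{S^{d-1}}I(e,b)\,de\Big).$$
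Fix $\varepsilon$ and $b$ so small that the last term is at most $Ar/2$, and then fix $R=R_\varepsilon$. For some $r_1>0$ we obtain
$$S(r)\le Ckr+Ar/2\qquad(R/k\le r\le r_1).$$
When $d=0$, the same inequality follows directly from (3.4) and (3.7), for large $R$ and small $r_1$. For $r\ge r_1$ it follows from $u\le Ck$.

Thus $A\le Ck+A/2$, so $A\le2Ck$. This proves (a). Part (b) is (3.9) with $\eta=r$ and this bound on $A$, after increasing each $R_\varepsilon$ to at least $R$. $\square$

**Remark 3.3.** Suppose $\mu=\mu'\sigma$ near $x$, with $\mu'$ positive and continuous. Take $G$ to be a compact neighbourhood of $x$ in $M$. Then $\delta\le C|\rho|$ near $x$, and $I(e,b)\le Cb^\alpha$. So all nearby points of $M$ are good, and Proposition 3.2 holds at them with uniform constants.

## 4. Limits of rescaled sections

Use normal coordinates and the normal frame at $x$. Let $\Delta\subset\mathbb R^d$ be a convex body, with support function $h$, such that $Q_\xi>0$ on $\operatorname{int}\Delta$. Let $\mathcal H$ be the space of functions
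$$F(z,w)=\int_\Delta f(z,\xi)e^{-i\xi\cdot w}\,d\xi,$$
where $f(\cdot,\xi)$ is entire for a.e. $\xi$ and
$$\|F\|_{\mathcal H}^2=\int_{M_0}|F|^2e^{-2Q}d\sigma_0=(2\pi)^d\int_\Delta\int_{\mathbb C^m}|f|^2e^{-2Q_\xi}\,dz\,d\xi<\infty.$$
The second equality is Plancherel's theorem.

The Fock space with weight $e^{-2Q_\xi}$ has reproducing kernel $(2/\pi)^m\det Q_\xi\,e^{2Q_\xi(z,z')}$. So $\mathcal H$ is a Hilbert space of entire functions whose reproducing kernel is (1.3). Polynomials are dense in each Fock space. Hence the span $\mathcal D$ of the functions
$$z^J\int g(\xi)e^{-i\xi\cdot w}d\xi,\qquad J\in\mathbb N^m,\quad g\in C_c^\infty(\operatorname{int}\Delta),$$
is dense in $\mathcal H$.

**Proposition 4.1.** *Let $x$ be good. Suppose there is a function $v$ near $x$ such that*
$$v\le h(\rho_0)+o(\|\zeta\|),\qquad \limsup_k\tfrac1{2k}\log B_k(\zeta_k)\le v(\zeta)\ \text{ whenever }\zeta_k\to\zeta.\tag{4.1}$$
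*If $\|s_k\|^2\le k^{-n}$, then the functions $s_k\circ D_{1/k}$ are locally uniformly bounded. Every subsequential limit $F$ lies in $\mathcal H$ and satisfies $\mu'(x)\|F\|_{\mathcal H}^2\le1$.*

*Proof.* Proposition 3.2(a) and (2.2) give local boundedness and $|F|\le e^{Q+C(1+\|\zeta\|)}$. By (2.3),
$$\mu'(x)\int_{M_0}|F|^2e^{-2Q}d\sigma_0\le1.$$
This finishes the case $d=0$.

Let $d\ge1$. Fix $p\in M_0$ and a unit vector $e$ with $I(e,b)\to0$. Choose $p_k\in M$ with $D_kp_k\to p$. Given $\gamma>0$, for all small $b$ we have $v(0,\tau e)\le h(e)\operatorname{Im}\tau+\gamma b/2$ on the upper semicircle $|\tau|=b$. By (4.1), condition (3.6) then holds for $s_k$ and $p_k$, with $\beta=h(e)$, once $k$ is large.

Apply Proposition 3.2(b) with $r=\lambda/k$, where $\lambda$ is large. Let $k\to\infty$, then $\lambda\to\infty$, and finally $\varepsilon,b,\gamma\to0$. The result is
$$\limsup_{\lambda\to\infty}\lambda^{-1}\log|F(p+(0,i\lambda e))|\le h(e).\tag{4.2}$$

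For a.e. $z$, the function $\Phi(w)=F(z,w-iH(z))$ has exponential type and belongs to $L^2(\mathbb R^d)$. By the Paley–Wiener theorem, $\Phi(w)=\int g(\xi)e^{-i\xi\cdot w}d\xi$ with $g\in L^2$ compactly supported. By (4.2) and the Plancherel–Pólya inequality on lines parallel to $e$,
$$\int|g|^2e^{2\lambda\xi\cdot e}d\xi\le e^{2\lambda h(e)}\int|g|^2d\xi\qquad(\lambda>0).$$
So $g$ is supported in $\{\xi\cdot e\le h(e)\}$ for a dense set of $e$, and hence in $\Delta$.

This represents $F$ in the required form, with $f=ge^{\xi\cdot H(z)}$. Since $\bar\partial_zF=0$ and the Fourier transform is injective, $\bar\partial_zf=0$ as a distribution. Thus $f(\cdot,\xi)$ is entire for a.e. $\xi$. $\square$

## 5. The envelope near $M$

In §§5–7, $(E,\phi)$ is regular and $M$ is relatively open in $E$. Put $v=V-\phi$. Let $Z$ be the augmented base locus of $L$. It is a proper analytic subset, empty when $L$ is ample. Call $u$ *$\phi$-psh* if $u+\phi$ is psh. We need three facts.

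**(V1)** *The function $v$ is continuous on $X\setminus Z$.*

By regularity and upper semicontinuity, there is a smooth weight $\tilde\phi\ge V$ with $\tilde\phi\le\phi+\varepsilon$ on $E$. The largest psh weight below $\tilde\phi$ lies between $V$ and $V+\varepsilon$. It is continuous, in fact locally $C^{1,1}$, off $Z$ by [Be]. Let $\varepsilon\to0$.

**(V2)** *Let $O$ be a small ball centred on $M$, and let $u$ be $\phi$-psh near $\bar O$. If $u\le0$ on $M\cap O$ and $u\le v$ on $\partial O$, then $u\le v$ on $O$.*

Indeed, replacing $v$ by $\max(u,v)$ on $O$ gives a competitor in the definition of $V$.

**(V3)** *Near each point of $M$ we have $v\le C_0|\rho|$.*

Bounds of this type are known [SZ]; here is a short proof. For $d=0$ it is regularity, so let $d\ge1$. Take small concentric balls $O\Subset O'$. At $\zeta\notin M$, choose a vector $\nu$ of bounded length with $\ell_\zeta(\nu)=\rho/|\rho|$.

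The Hessian of the Euclidean norm vanishes in the radial direction, so the Levi form of $|\rho|$ on $\nu$ is $O(1)$. That of $|\rho|^2$ is $\frac12+O(|\rho|)$. Put $\chi=|\rho|-C|\rho|^2$ and $\Omega=O'\cap\{0<|\rho|<\varepsilon_0\}$. For large $C$ and small $\varepsilon_0$, throughout $\Omega$ we have $\chi\ge|\rho|/2$, and the Levi form of $\chi$ on $\nu$ is at most $-1$.

For $a\in O\cap\Omega$, consider $v-C'|\zeta-a|^2-C_0\chi$. Choose $C'$ and then $C_0$ large, independently of $a$. This function is then $\le0$ on $\partial\Omega$, and strictly subharmonic on a small complex disc through each point of $\Omega$. So it has no positive maximum. Evaluating at $a$ proves (V3).

**Definition.** The *bulk* $\mathcal B$ is the set of $x\in M\setminus Z$ for which there are $c>0$ and a $\phi$-psh function $u$ near $x$ with
$$u(x)=0,\qquad u\le v-c|\zeta-x|^2.\tag{5.1}$$

**Lemma 5.1.** $\mu_{\rm eq}(M\setminus\mathcal B)=0$.

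*Proof.* Let $\omega$ be the positive curvature form of an ample bundle $L'$. For small rational $t>0$, define $V_t$ as $V$ was defined, but using only weights with curvature $\ge t\omega$. Then $V_t\le V$. Put $\Gamma_t=E\cap\{V_t=\phi\}$. Taking $u=V_t-\phi-c|\zeta-x|^2$ shows that $(\Gamma_t\cap M)\setminus Z\subset\mathcal B$.

Apply [BB, Proposition 1.10] to the big $\mathbb Q$-line bundle $L-tL'$. It says that the non-pluripolar measure $(dd^cV_t-t\omega)^n$, whose mass is $\operatorname{vol}(L-tL')$, is carried by $\Gamma_t$.

For locally bounded psh functions $\psi_1\le\psi_2$, Demailly's inequality for the maximum gives $\mathbf 1_{\{\psi_1=\psi_2\}}(dd^c\psi_1)^n\le(dd^c\psi_2)^n$. Both $V_t$ and $V$ are locally bounded off a proper analytic set, and they agree on $\Gamma_t$. Hence
$$\mu_{\rm eq}(\Gamma_t)\ge\operatorname{vol}(L-tL')/\operatorname{vol}(L)\to1\qquad(t\to0).$$
Since $\mu_{\rm eq}(Z)=0$, the lemma follows. $\square$

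**Proposition 5.2.** *The bulk is open in $M$. For $x\in\mathcal B$, (1.2) holds with a convex body $\Delta_x$ that depends continuously on $x$, and $Q_\xi>0$ on $\operatorname{int}\Delta_x$.*

*Proof.* Let $u$ satisfy (5.1), and fix a small ball $O$ centred at $x$.

*Step 1: approximate translations.* For $a,b$ near $x$, not necessarily on $M$, let $T=\kappa_b^{-1}\kappa_a$. Then $T(a)=b$, and $\rho\circ T-\rho$ has zero differential at $a$.

As $a,b\to x$, the affine map $T$ tends to the identity. So, near $\bar O$, the functions $\rho\circ T-\rho$ and $\phi\circ T-\phi$ tend to $0$ in $C^2$, and $v\circ T\to v$ uniformly by (V1). Hence there is $\eta=\eta(a,b)\to0$ such that
$$|\rho(T\zeta)|\le|\rho(a)-\rho(b)|+\eta|\zeta-a|^2\qquad(\zeta\in M\cap\bar O),$$
and such that
$$\psi^{a,b}=\psi\circ T+\eta|\zeta-a|^2-C_0|\rho(a)-\rho(b)|$$
is $\phi$-psh whenever $\psi$ is. By (V3) and (V1),
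$$v^{a,b}\le(C_0+1)\eta|\zeta-a|^2\ \text{ on }M\cap\bar O,\qquad v^{a,b}\le v+o(1)\ \text{ on }\partial O.\tag{5.2}$$

*Step 2: comparison.* Put $u_a=u^{a,x}$. For $a$ near $x$, (5.1) gives $u_a\le v^{a,x}-\frac{3c}4|\zeta-a|^2$. By (5.2), we may apply (V2) to $u_a+\frac c2|\zeta-a|^2$. Thus
$$u_a\le v-\tfrac c2|\zeta-a|^2\ \text{ on }\bar O,\qquad u_a(a)=-C_0|\rho(a)|.\tag{5.3}$$
Taking $a\in M$ shows that $\mathcal B$ is open. Evaluating at $a$ and using (V3) shows that $|v|\le C_0|\rho|$ near $x$.

Fix $\varepsilon\in(0,1)$. By (5.2) and (5.3), (V2) applies to $(1-\varepsilon)v^{a,b}+\varepsilon u_a$ once $a,b$ are close enough to $x$. Evaluating at $a$ gives
$$v(a)\ge(1-\varepsilon)v(b)-C_0|\rho(a)-\rho(b)|-\varepsilon C_0|\rho(a)|.$$
By symmetry,
$$|v(a)-v(b)|\le C_0|\rho(a)-\rho(b)|+o\big(|\rho(a)|+|\rho(b)|\big)\qquad(a,b\to x).\tag{5.4}$$

*Step 3: the blow-up is unique.* In normal coordinates put $v_r=r^{-1}v\circ D_r$. By (5.4), locally uniformly as $r\to0$,
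$$|v_r(\zeta)-v_r(\zeta')|\le C_0|\rho_0(\zeta)-\rho_0(\zeta')|+o(1).$$
So every sequence $r\to0$ has a subsequence $r_j$ along which $v_{r_j}\to g(\rho_0)$ locally uniformly, with $g$ Lipschitz and $g(0)=0$. The function $Q+g(\rho_0)$ is psh. Restricting it to $z=0$ shows that $g$ is convex.

Fix $y\in\mathbb R^d$. For a suitable $C$, the function $f_j(\tau)=v_{r_j}(0,\tau y)+Cr_j|\tau|^2$ is subharmonic. By (V3), $f_j\le C'r_j\tau^2$ on $[-1,1]$. By convexity of $g$, $f_j\le g(y)\operatorname{Im}\tau+o(1)$ on the upper unit semicircle.

The harmonic function $\operatorname{Re}(\tau^2)+2\operatorname{Im}\tau$ equals $\tau^2$ on the diameter and is at least $1$ on the semicircle. The maximum principle therefore gives $\varepsilon_j\to0$ with
$$f_j(it)\le(g(y)+2\varepsilon_j)\,t\qquad(0<t<1).$$
Consequently $\limsup_{r\to0}v(0,iry)/r\le g(y)$ for every subsequential limit $g$. It follows that
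$$h(y)=\lim_{r\to0^+}v(0,iry)/r$$
exists and equals every such $g$. Being convex and positively homogeneous, $h$ is the support function of a compact convex set $\Delta_x$.

Now (5.4) with $b=(0,i\rho(a))$ gives (1.2). That expansion holds as $\zeta\to x$ through all points. So $h_{x'}\to h_x$ uniformly on the unit sphere as $x'\to x$ in $M$.

*Step 4: nondegeneracy.* The function $|\rho|+C|\zeta-x|^2$ is psh for large $C$. So for small $c'>0$, (V2) applies to $u+\frac c2|\zeta-x|^2+c'|\rho|$. Hence $u\le v-c'|\rho|$.

Apply the sub-mean inequality to $u+\phi$ on the circles $(0,re^{i\theta}y)$, and let $r\to0$. This gives $h(y)+h(-y)\ge2c'|y|$, so $\Delta_x$ has nonempty interior. On the circles $(re^{i\theta}z,0)$, the same argument and (5.1) give
$$\max_{\xi\in\Delta_x}Q_\xi(z)=Q(z)+h(H(z))>0\qquad(z\ne0).$$

Finally, suppose $h$ is differentiable at $y$ with gradient $\xi$. The sub-mean inequality for $Q+h(\rho_0)$ on the circles $(re^{i\theta}z,iy)$ gives $Q_\xi(z)\ge0$. The closed convex hull of these gradients is $\Delta_x$. So for $z\ne0$, the affine function $\xi\mapsto Q_\xi(z)$ is nonnegative on $\Delta_x$ and not identically zero. It is therefore positive in the interior. $\square$

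## 6. Peak sections

Take $\Delta=\Delta_x$ in §4. The next result uses $\operatorname{supp}\mu\subset E$, but not the Bernstein–Markov property.

**Proposition 6.1.** *Let $x\in\mathcal B$ satisfy (2.1), with $\mu'(x)=0$ allowed. For each $F\in\mathcal D$ there are $s_k\in H^0(X,L^k)$ such that*
$$s_k\circ D_{1/k}\to F\ \text{ locally uniformly},\qquad k^n\|s_k\|^2\to\mu'(x)\|F\|_{\mathcal H}^2.$$

*Proof.* Put $U=Q+h(\rho_0)$ and $\Theta=|\rho_0|+|z|^2$. Both are homogeneous of degree one under $D_r$. For $\xi$ in a compact subset of $\operatorname{int}\Delta$, there is $c>0$ with
$$\xi\cdot\operatorname{Im}w=Q+\xi\cdot\rho_0-Q_\xi\le U-4c\,\Theta.$$
Integration by parts in $\xi$ therefore gives
$$|F|\le C(1+\|\zeta\|)^{-n-1}e^{U-3c\Theta}.$$

By (1.2) and (2.2), $V\ge U-c\Theta-C_3|w|^2$ near $0$, for some $C_3$. Define
$$\Phi_k(\zeta)=F(D_k\zeta)\,e^{-k(C_3+c)\,w\cdot w}.$$
We have $\operatorname{Re}(w\cdot w)=|w|^2-2|\operatorname{Im}w|^2$ and $|\operatorname{Im}w|^2=O(\Theta^2)$. So on a small ball $O$, independent of $k$,
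$$|\Phi_k|\le C(1+k\|\zeta\|)^{-n-1}e^{k(V-c|\zeta|^2)}.\tag{6.1}$$
Take $\chi\in C_c^\infty(O)$ equal to $1$ near $0$. Then $|\Phi_k\bar\partial\chi|\le Ce^{k(V-3c_1)}$ for some $c_1>0$.

Since $x\notin Z$, there is a weight $\psi_+\le V$ on $L$, bounded on $\bar O$, whose curvature dominates a Kähler form. For small $\theta>0$, the weight $\psi=(1-\theta)V+\theta\psi_+$ satisfies $\psi\le V$ on $X$ and $\psi\ge V-c_1$ on $O$.

For large $k$, the weight $k\psi$ gives $L^k\otimes K_X^{-1}$ a singular metric whose curvature dominates a fixed Kähler form. The Hörmander–Demailly estimate [D2, Chapter 5] yields a smooth section $g_k$ with $\bar\partial g_k=\Phi_k\bar\partial\chi$ and
$$\int_X|g_k|^2e^{-2kV}\le\int_X|g_k|^2e^{-2k\psi}\le C\int_X|\Phi_k\bar\partial\chi|^2e^{-2k\psi}\le C'e^{-4c_1k}.$$

By regularity, $V\le\phi+c_1/2$ on a neighbourhood of $E$. On balls of a fixed small radius, on which $\phi$ oscillates by at most $c_1/2$, use the interior estimate
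$$|g(\text{centre})|\le C\big(\|g\|_{L^2}+\sup|\bar\partial g|\big).$$
It gives $|g_k|_{k\phi}\le Ce^{-c_1k}$ on a neighbourhood of $E$.

Set $s_k=\chi\Phi_k-g_k$. This section is holomorphic, and $s_k\circ D_{1/k}\to F$. By (6.1), $|\Phi_k|_{k\phi}\le C(1+k\|\zeta\|)^{-n-1}$ on $E\cap O$. Together with (2.3), this gives the convergence of the norms. $\square$

## 7. Proof of Theorem B

The Bernstein–Markov property and the definition of $V$ give $\frac1{2k}\log B_k\le v+o(1)$ uniformly on $X$. By (1.2), condition (4.1) therefore holds at every $x\in\mathcal B$, with $\Delta=\Delta_x$.

**Part 3.** Let $x\in\mathcal B$ be good, and let $\lambda$ be a finite linear combination of point evaluations on $\mathbb C^n$. Then
$$\sup_{\|s\|^2\le k^{-n}}|\lambda(s\circ D_{1/k})|^2\ \longrightarrow\ \frac1{\mu'(x)}\sup_{\|F\|_{\mathcal H}\le1}|\lambda(F)|^2.$$
Proposition 4.1 bounds the upper limit. Proposition 6.1 and the density of $\mathcal D$ bound the lower limit.

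The two sides are Hermitian forms in the coefficients of $\lambda$. Their matrices are the values of the rescaled kernel and of $\mathcal K_x/\mu'(x)$. Polarization gives pointwise convergence of the kernels, and Montel's theorem makes it locally uniform.

Taking $\zeta=\zeta'=0$ gives
$$k^n/B_k(x)\to\mu'(x)/\mathcal K_x(0,0).\tag{7.1}$$
If $x\in\mathcal B$ satisfies (2.1) with $\mu'(x)=0$, then (7.1) follows from Proposition 6.1 applied to any $F$ with $F(0)\ne0$. So (7.1) holds almost everywhere on $\mathcal B$.

**Uniformity in part 4.** Suppose $\mu=\mu'\sigma$ near $x\in\mathcal B$, with $\mu'$ positive and continuous. Let $x_k\to x$ in $M$, and at stage $k$ use normal coordinates at $x_k$. These converge to the normal coordinates at $x$. Every input to Propositions 4.1 and 6.1 remains valid:

- Proposition 3.2 holds with uniform constants, by Remark 3.3.
- For each $\varepsilon$, (2.2) holds on a fixed ball for large $k$, with the forms $H$ and $Q$ of the point $x$.
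- The expansion (1.2) concerns a full neighbourhood of $x$.
- (2.3) holds by continuity of $\mu'$.

So the kernels rescaled at $x_k$ converge to $\mathcal K_x/\mu'(x)$. This limit is continuous in $x$, so the convergence is locally uniform in $x$.

**Parts 1 and 2.** In view of Lemma 5.1 and Proposition 5.2, it remains to identify $\mu_{\rm eq}$ on $\mathcal B$. Take small concentric balls $O\Subset O'$ centred in $\mathcal B$, and put
$$\nu=\mu|_{X\setminus O}+\sigma|_{O'}.$$
Lemma 3.1, applied to $\nu$ and $G=M\cap\bar O$, gives $\sup_G|s|_{k\phi}\le e^{o(k)}\|s\|_\nu$. Hence $\|s\|_\mu\le e^{o(k)}\|s\|_\nu$, and $\nu$ is Bernstein–Markov.

On $O$ we have $\nu=\sigma$. By what we just proved, the Bergman function of $\nu$ satisfies $k^{-n}B_k^\nu(x)\to\mathcal K_x(0,0)$ locally uniformly on $M\cap O$. Apply (1.1) to $\nu$, and use $N_k\sim\operatorname{vol}(L)k^n/n!$. This gives
$$\mu_{\rm eq}=\frac{n!}{\operatorname{vol}(L)}\,\mathcal K_x(0,0)\,\sigma\quad\text{on }O.$$
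Part 1 follows, and (7.1) becomes part 2. $\square$

## 8. Proof of Theorem C

We may assume that $E$ has positive length. Let
$$g(\zeta)=\int\log|\zeta-t|\,d\mu_{\rm eq}(t)-\log\operatorname{cap}E\ \ge0$$
be its Green function. By [ST, Theorem 3.2.1], regularity of $\mu$ gives $\limsup\frac1{2k}\log K_k(\zeta_k,\zeta_k)\le g(\zeta)$ whenever $\zeta_k\to\zeta$.

In each half-plane, $g$ is the Poisson integral of $g|_{\mathbb R}$, because this is true of $\log|\zeta-t|$ for real $t$. For a.e. $x\in E$ we have $g(x)=0$, and Fatou's theorem gives $\partial_\eta g(x+i\eta)\to\pi\mu'_{\rm eq}(x)<\infty$ as $\eta\downarrow0$. By monotone convergence,
$$\beta:=\pi\mu'_{\rm eq}(x)=\lim_{\eta\downarrow0}\frac{g(x+i\eta)}\eta=\frac1\pi\int_{\mathbb R}\frac{g(t)}{(t-x)^2}\,dt>0.\tag{8.1}$$

Dominated convergence in the Poisson integral gives $g(x+r\zeta)/r\to\beta|\operatorname{Im}\zeta|$ for nonreal $\zeta$. By Jensen's formula, the mean of $g$ on the circle $|\zeta-x|=r$ is
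$$\int_0^r\mu_{\rm eq}([x-t,x+t])\,\frac{dt}t=O(r).$$
So the nonnegative subharmonic functions $g(x+r\zeta)/r$ are locally uniformly bounded. Hartogs' lemma now gives
$$g(x+\zeta)\le\beta|\operatorname{Im}\zeta|+o(|\zeta|).$$
Thus Proposition 4.1 applies, with $M=\mathbb R$ and $\Delta=[-\beta,\beta]$, at a.e. $x$ with $\mu'(x)>0$.

For peak functions use $E_j=\{t\in\mathbb R:\operatorname{dist}(t,E)\le1/j\}$. This is a finite union of intervals, so it is regular. Its Green function $g_j$ is at least $c|\operatorname{Im}\zeta|$ near $x$. Hence $u=-\operatorname{Re}\big((\zeta-x)^2\big)$ satisfies (5.1), and $x$ lies in the bulk of $E_j$.

The corresponding convex body is $[-\beta_j,\beta_j]$, where $\beta_j$ is the integral in (8.1) with $g_j$ in place of $g$. Since $g_j\uparrow g$ off a polar set, $\beta_j\uparrow\beta$. So for each $F\in\mathcal D$, Proposition 6.1 applies with $E_j$ in place of $E$ once $j$ is large.

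The proof of part 3 and of (7.1) in §7 now goes through, with limit kernel
$$\frac1{2\pi}\int_{-\beta}^\beta e^{-i\xi(a-\bar b)}d\xi=\frac{\sin\beta(a-\bar b)}{\pi(a-\bar b)}.\qquad\square$$

## 9. Consequences

**Corollary 9.1 (real sets; the Berman–Ortega-Cerdà conjecture).** *Consider unweighted polynomials of degree at most $k$.*

(a) *If $E\subset\mathbb R^n$ is any regular compact set, its whole interior is bulk. For every Bernstein–Markov measure and a.e. interior point $x$ with $\mu'(x)>0$,*
$$k^{-n}K_k\Big(x+\frac ak,x+\frac bk\Big)\to\frac1{(2\pi)^n\mu'(x)}\int_{\Delta_x}e^{-i\xi\cdot(a-\bar b)}d\xi.$$
*The support function of $\Delta_x$ is $y\mapsto\lim_{t\downarrow0}V(x+ity)/t$.*

(b) *If $M\subset\mathbb R^N$ is a compact, nonsingular, irreducible real algebraic variety, Theorem B holds with $\mathcal B=E=M$. In particular, for a volume form $\mu$, we have $B_k/N_k\to d\mu_{\rm eq}/d\mu$ uniformly on $M$.*

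Lebesgue measure on an arbitrary convex body is covered by (a). There the convergence is locally uniform in the interior, by Theorem B(4).

*Proof.* In both cases, comparison with a large cube gives $v\ge c|\operatorname{Im}\zeta|$ near $E$. So $u=-\operatorname{Re}\sum(\zeta_i-x_i)^2$ satisfies (5.1). This proves (a).

For (b), let $X$ resolve the projective closure of the complexification of $M$, and let $L$ be the pullback of $\mathcal O(1)$. The resolution can be chosen to be an isomorphism near $M$, so $M\cap Z=\emptyset$. Regularity, and the Bernstein–Markov property of volume forms, are proved in [BO].

The polynomials may form a proper subspace of $H^0(X,L^k)$, whose dimension is $N_k(1+o(1))$. This does not affect Proposition 4.1. The section ring is a finite module over the homogeneous coordinate ring, and the quotient is supported away from $x$. So some $\tau\in H^0(X,L^{k_0})$ with $\tau(x)\ne0$ multiplies every section into the polynomials. In Proposition 6.1, replace $s_k$ by $\tau s_{k-k_0}/\tau(x)$. $\square$

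**Corollary 9.2 (pseudoconvex boundaries).** *Let $\Omega\subset\mathbb C^n$ be smoothly bounded and strictly pseudoconvex, with polynomially convex closure. For unweighted polynomials on $E=M=\partial\Omega$, Theorem B holds with $\mathcal B=M$. Up to a linear change of variables and a constant factor, $\mathcal K_x$ is the kernel of the unit sphere.*

*Proof.* The set $E$ is regular [MV]. Also $V=0$ on $\bar\Omega$ and $V>0$ outside. Let $\rho$ be a strictly psh defining function. Gluing as in (V2) on a thin shell $\{|\rho|<\varepsilon\}$ gives $c\rho\le V$ there, for some $c>0$. So $u=c\rho-c'|\zeta-x|^2$ satisfies (5.1) for small $c'>0$. Finally $Q=0$, $H>0$, and $\Delta_x=[0,\beta]$ for some $\beta>0$. $\square$

**Corollary 9.3 (Jacobi matrices).** *For every bounded half-line Jacobi matrix and a.e. energy in the essential support of its absolutely continuous spectrum, every solution $(\psi_j)$ of the eigenvalue recurrence satisfies*
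$$\sum_{j\le k}|\psi_j|^2=O(k).$$

*Proof.* Apply Theorem A to the spectral measures of the matrix and of the matrix with its first row and column removed. Their densities are positive on the same set, up to a null set. Their orthonormal polynomials, with the index shifted in the second case, span the solutions. $\square$

Last and Simon [LS] proved this bound along a subsequence of $k$, and for all $k$ with a logarithmic loss. The unaveraged statement $\psi_j=O(1)$, known as the Schrödinger conjecture, is false [Av].

The last corollary answers, in the present setting, the question about $L^\infty$ symbols in [F1, Remark 1.6]. Let $T_k(f)$ be the compression of multiplication by $f$ to $H^0(X,L^k)$. Let $\|\cdot\|_p$ be the Schatten norm defined with the normalized trace.

**Corollary 9.4 (bounded Toeplitz symbols).** *In Theorem B, suppose also that $\mu_{\rm eq}(E\setminus M)=0$ and that $\mu'>0$ holds $\mu_{\rm eq}$-a.e. Then (1.1) holds in total variation. For all bounded Borel functions $f,g$ and all $1\le p<\infty$,*
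$$\|T_k(f)T_k(g)-T_k(fg)\|_p\to0.$$
*For real $f$, the eigenvalue distribution of $T_k(f)$ converges to $f_*\mu_{\rm eq}$.*

*Proof.* Theorem B(2) and Scheffé's lemma give convergence in total variation. Hence
$$\limsup_k\|T_k(f)\|_2^2\le\lim_kN_k^{-1}\int|f|^2B_k\,d\mu=\int|f|^2d\mu_{\rm eq}.$$
Approximate $f$ and $g$ in $L^2(\mu_{\rm eq})$ by uniformly bounded continuous functions. For continuous symbols the product formula is proved in [F1, F2]. This gives the case $p=2$. The other cases follow because the operator norms are uniformly bounded.

The product formula gives $N_k^{-1}\operatorname{Tr}T_k(f)^l\to\int f^l\,d\mu_{\rm eq}$ for every $l$, which proves the last assertion. $\square$
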